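# Hajós' conjecture for highly connected regular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hajós conjectured in the 1960s that every Eulerian graph on $n$ vertices can be decomposed into at most $\lfloor (n-1)/2\rfloor$ cycles. Girão, Granet, Kühn and Osthus obtained the bound $n/2+o(n)$ for graphs of linear minimum degree. We prove the exact conjecture for a class of graphs which is subject to no density condition. There is an absolute constant $K$ such that the following hold.

(i) Every $K$-connected regular Eulerian graph satisfies Hajós' conjecture.

(ii) More generally, so does every Eulerian graph $G$ with connectivity at least $K(\Delta(G)-\delta(G)+1)$.

(iii) Every $d$-regular Eulerian graph on $n$ vertices can be decomposed into at most $n/2+Kn/d$ cycles.

## 1. Introduction

### 1.1. Background

A graph is *Eulerian* if all its degrees are even, or equivalently if its edges can be partitioned into cycles. Write $c(G)$ for the least number of cycles in such a partition. Clearly $c(G)\ge\Delta(G)/2$, and Walecki's decomposition of $K_{2k+1}$ attains this bound. The basic result for general graphs allows paths as well as cycles.

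**Theorem 1.1** (Lovász [12]). *Every graph on $n$ vertices has a decomposition into at most $n/2$ paths and cycles.*

Hajós (see [12]) proposed that the paths are unnecessary in Eulerian graphs.

**Conjecture 1.2** (Hajós). *Every Eulerian graph $G$ on $n$ vertices satisfies $c(G)\le\lfloor (n-1)/2\rfloor$.*

The conjecture is known for some sparse classes, such as planar graphs [16] and graphs of pathwidth at most six [6], and for $n\le12$ [9]. Fan [4] proved its covering version. Among large dense graphs, $c(G)=\Delta(G)/2$ holds for regular robust expanders [11], for regular graphs of degree at least $\lfloor n/2\rfloor$ [3], and for almost regular quasirandom graphs [8]. Girão, Granet, Kühn and Osthus treated all dense graphs asymptotically.

**Theorem 1.3** ([7]). *For all $\alpha,\theta,p>0$ there is $n_0$ such that the following hold for every Eulerian graph $G$ on $n\ge n_0$ vertices with $\delta(G)\ge\alpha n$.*

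*(i) $c(G)\le n/2+\theta n$.*

*(ii) If $e(A,B)\ge p|A||B|$ for every partition $A\cup B$ of $V(G)$ with $|A|,|B|\ge\alpha n/2$, then $c(G)\le\Delta(G)/2+\theta n$.*

Without a density assumption, even the bound $c(G)=O(n)$ was long open. It is equivalent to the Erdős–Gallai conjecture. After advances by Conlon, Fox and Sudakov [2] and by Bucić and Montgomery [1], that conjecture was recently proved by OpenAI [14] and by Kim [10].

**Theorem 1.4** ([10, 14]). *There is a constant $C_0$ such that every graph on $n$ vertices has a decomposition into at most $C_0n$ cycles and edges. In particular, $c(G)\le C_0n$ if $G$ is Eulerian.*

### 1.2. New results

Our main result is that Conjecture 1.2 holds exactly for regular graphs of large constant connectivity. The degree may be bounded, linear in $n$, or anywhere in between. We write $\kappa(G)$ for the vertex connectivity of $G$.

**Theorem 1.5.** *There is a constant $K$ such that Hajós' conjecture holds for every Eulerian graph $G$ with $\kappa(G)\ge K(\Delta(G)-\delta(G)+1)$. In particular, it holds for every $K$-connected regular Eulerian graph.*

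This is a consequence of the following bound, which applies to all Eulerian graphs.

**Theorem 1.6.** *There is a constant $C\ge1$ such that every Eulerian graph $G$ on $n$ vertices with maximum degree $\Delta>0$, minimum degree $\delta$ and connectivity $\kappa$ satisfies*
$$c(G)\le\max\left\{\frac{\Delta}{2},\ \frac n2+\Big(C(\Delta-\delta+1)-\frac{\kappa}{C}\Big)\frac n\Delta\right\}.$$

Indeed, if $\kappa\ge2C^2(\Delta-\delta+1)$, then the second term is at most $n/2-1$, and Theorem 1.5 follows. For regular graphs, the saving of order $\kappa n/\Delta$ cannot be improved (see Section 6).

Connected vertex-transitive graphs of degree $d$ have connectivity at least $2d/3$ [18]. So we also obtain the following.

**Corollary 1.7.**

*(i) Every $d$-regular Eulerian graph on $n$ vertices, where $d>0$, satisfies $c(G)\le n/2+Cn/d$.*

*(ii) Hajós' conjecture holds for all vertex-transitive graphs of sufficiently large even degree.*

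Thus, for dense regular graphs, the error term in Theorem 1.3(i) can be replaced by a constant. Conjecture 1.2 remains open in general. In Section 6 we show that removing the connectivity assumption for regular graphs would give $c(G)<n$ for all Eulerian graphs.

### 1.3. Organisation of the paper

Section 2 outlines the argument, and Section 3 contains notation and quoted results. In Section 4 we decompose almost complete graphs and graphs in which small sets expand. Theorem 1.6 is proved in Section 5, and Section 6 contains some remarks.

## 2. Proof overview of the main theorem

Suppose for simplicity that $G$ is $d$-regular. Disjoint copies of $K_{d+1}$ need almost $n/2$ cycles, so the almost complete parts of $G$ must be treated without any error term. Everywhere else we save a constant fraction of the budget.

**Step 1: Partitioning the vertices.** We split $V(G)$ into dense *pieces* with small boundary, a set $Y$ in which small subsets expand, and a small exceptional set $Z$. A piece with roughly $d$ vertices is almost complete, and we extend it to a *core*.

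**Step 2: Saving cycles at the cores.** A cycle *sweeps* a core if it contains all its vertices. This lowers by one the number of cycles needed for that core, so a cycle sweeping two cores is a net gain. We find enough such cycles to pay for all errors caused by the cores. Connectivity is used only here.

**Step 3: Covering the edges outside the pieces.** Most edges leaving a piece are paired up and absorbed by that piece. We contract the remaining ones to obtain a simple graph. This graph needs few cycles, because small subsets of $Y$ expand (Lemma 4.4).

**Step 4: Decomposing the pieces.** Cores are decomposed optimally by Lemma 4.1, and larger pieces by Theorem 1.3(ii).

Closing paths into cycles through reserved edges and random vertex sets is an idea used in [1, 2, 7, 10]. Pairing the edges at exceptional vertices appears in [7, 10]. In Lemma 4.4 we reopen and merge the resulting cycles repeatedly, which avoids the logarithmic loss of a greedy procedure.

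## 3. Notation, definitions, and tools

Graphs are simple. For a vertex set $S$, let $\partial S$ be the number of edges with exactly one end in $S$. A *cherry* is a path with two edges. An edge is *uncovered* if it lies in none of the cycles chosen so far. We write $a\ll b$ if $a$ is sufficiently small in terms of $b$, and we choose hierarchies from right to left. Rounding is omitted where it is immaterial.

We use Chernoff's inequality, König's theorem, and the fact that a graph on $m$ vertices with minimum degree at least $(m+1)/2$ has a Hamilton path between any two vertices.

A graph on $m$ vertices is *$(\varepsilon,p)$-random* if all its degrees are $(p\pm\varepsilon)m$, and any two disjoint sets of size at least $\varepsilon m$ have density $p\pm\varepsilon$ between them.

**Theorem 3.1.** *For all $0<p<1$ and $\theta>0$ there is $\varepsilon>0$ such that the following hold for every sufficiently large $(\varepsilon,p)$-random graph $H$ on $m$ vertices.*

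*(i) (Frieze and Krivelevich [5]) $H$ contains $(p-\theta)m/2$ edge-disjoint Hamilton cycles.*

*(ii) (Glock, Kühn and Osthus [8]) If $H$ is Eulerian, then $c(H)=\Delta(H)/2$.*

## 4. Preliminary results

### 4.1. Almost complete graphs

The next lemma allows a few additional vertices whose degrees are arbitrary.

**Lemma 4.1.** *There is $\eta_0>0$ such that the following holds for all large $m$. Let $H$ be an Eulerian graph whose vertex set is partitioned into a set $P$ and an independent set $X$. Suppose that $|P|=m$, $|X|\le\eta_0m$ and $\delta(H[P])\ge(1-\eta_0)m$. Then $c(H)=\Delta(H)/2$.*

*Proof.* Let $\eta_0\ll\theta\ll1/T\ll1$ with $T\in\mathbb N$. Put
$$D=\Delta(H),\quad a=\lfloor m/(2T)\rfloor,\quad h=\lfloor(a-\theta m)/2\rfloor,\quad D_1=D-2Th.$$
Then $D=(1\pm\eta_0)m$ and $D_1=m/2\pm a$. Split $H[P]$ at random into $R_0,R_1,\dots,R_T$, placing each edge in $R_0$ with probability $1/2$ and in each other $R_j$ with probability $1/(2T)$.

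Call $x\in X$ *large* if $d(x)\ge m/2$, and *small* otherwise. For large $x$, let $j(x)\ge0$ be least such that $d(x)-2hj(x)\le D_1$. For small $x$, let $j(x)=\lfloor d(x)/a\rfloor$. In both cases $j(x)\le T$ and $aj(x)\le d(x)$. Add $x$ to each of $R_1,\dots,R_{j(x)}$, together with $a$ of its edges, using different edges each time.

With high probability, each of $R_1,\dots,R_T$ is now $(O(\sqrt{\eta_0}),1/(2T))$-random. By Theorem 3.1(i), we can remove $h$ Hamilton cycles from each. Let $U$ consist of $P$ and the large vertices. Every vertex of $U$ now has degree between $m/2-2a$ and $D_1$, and every small vertex has degree at most $2a$.

Split the edges at the small vertices into cherries centred there. Each cherry meets fewer than $2a$ others, so the cherries form $s\le2a$ families of vertex-disjoint cherries. For each family we remove one cycle containing the family and all of $U$. Throughout, the uncovered graph on $U$ is $(O(T^{-1/2}),1/2)$-random, since it contains all but $O(a)$ edges of $R_0$ at each vertex of $P$ and has the degrees just described.

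To find such a cycle, delete the at most $2\eta_0m$ ends of the cherries and take a Hamilton cycle of the rest of $U$. Now insert the cherries one by one. For a cherry with ends $u,u'$, choose neighbours $v$ of $u$ and $v'$ of $u'$ on the cycle, away from earlier cherries, whose successors $v^+,v'^+$ are joined by an uncovered edge outside the cycle. The density condition provides these. Replace $vv^+$ and $v'v'^+$ by $v^+v'^+$, $vu$, $v'u'$ and the cherry.

The remaining graph lies on $U$, is Eulerian, and has maximum degree at most $D_1-2s$. By Theorem 3.1(ii), the total number of cycles is at most $Th+s+(D_1-2s)/2=D/2$. ∎

### 4.2. Linear forests with few paths

The exchange argument below is modelled on the permutation counting in the recent proof of the Erdős–Sós conjecture (see [15]).

**Lemma 4.2.** *Let $d\ge2$, and let $L$ be a graph on $m\ge10d$ vertices with $\Delta(L)\le d$. Then $L$ contains at most $100d$ edge-disjoint linear forests which together have $O(m\log d)$ non-trivial paths and contain all but $O(m)$ edges of $L$.*

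*Proof.* Suppose first that $\Delta(L)\le D$, where $1\le D\le d$, and put $j=\lceil m/(10D)\rceil\le m/(5D)$. Order the vertices uniformly at random and place tokens on the first $j$. Process the other vertices in order. Let $T$ be the current set of token positions and $v$ the next vertex. If some $u\in T$ forms, together with $v$, a component of $L[T\cup\{v\}]$, move the token from $u$ to $v$. Otherwise do nothing. The tokens trace out at most $j$ vertex-disjoint paths.

At every time, the pair consisting of $T$ and the sequence of unprocessed vertices is uniformly distributed. Indeed, exchanging $u$ and $v$ under the stated condition is an involution on such pairs, and afterwards we only forget the first term of the sequence.

Fix an edge $uv$. At any given step, a token moves from $u$ to $v$ with probability at least
$$\frac{j}{m(m-1)}\Big(1-\frac{(j-1)(2D-2)}{m-2}\Big)\ge\frac{3j}{4m^2}.$$
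There are at least $4m/5$ steps, and $v$ is entered at most once. So $v$ is incident with an edge of the forest with probability at least $d_L(v)/(20D)$.

Remove $\lceil40D\rceil$ such random forests in succession. While a vertex has degree more than $D/2$, each forest lowers its degree with probability at least $1/40$. Hence its final degree exceeds $D/2$ with probability at most $e^{-D/8}$. Fix an outcome with at most $e^{-D/8}m$ such vertices, and discard their edges.

Doing this for $D=d,d/2,d/4,\dots$ uses at most $100d$ forests and $O(m)$ paths for each value of $D$. It discards at most $\sum_D De^{-D/8}m=O(m)$ edges. ∎

### 4.3. Graphs of large girth

**Lemma 4.3.** *If $H$ is an Eulerian graph on $m$ vertices with girth greater than $g\ge4$, then $c(H)=O(m/\sqrt g)$.*

*Proof.* A $C_4$-free graph of average degree $D\ge2$ has a cycle of length at least $D^2/500$. This is well known (see [17] for much more), and we recall the argument.

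Pass to a connected subgraph of minimum degree at least $D/2$, and let $\ell$ be its circumference. If it has at most $\ell$ vertices, let $S$ be its vertex set. Otherwise, in a depth-first search tree, choose a union $S$ of subtrees hanging from one vertex with $\ell\le|S|\le2\ell$. Then $S$ has at most $\ell$ outside neighbours, since these are nearby ancestors. In either case, at most $3|S|$ vertices span at least $|S|D/4$ edges. As a $C_4$-free graph on $j$ vertices has at most $j^{3/2}$ edges, the claim follows.

So $O(m/D)$ cycles reduce the average degree of $H$ from $2D$ to $D$, and $O(m/\sqrt g)$ cycles reduce it to $\sqrt g$. Any cycle decomposition of the rest has at most $m/\sqrt g$ cycles. ∎

### 4.4. Graphs in which small sets expand

It is important that the constants $M$ and $C_1$ in the next lemma do not depend on $\varphi$.

**Lemma 4.4.** *There are constants $M$ and $C_1$ such that the following holds for every $\varphi>0$ and all sufficiently large $d$. Let $H$ be an Eulerian graph with $\Delta(H)\le d$, whose vertex set is partitioned into $Y$ and $Z$. Suppose that $\delta(H[Y])\ge d/4$, and that $e(S,Y\setminus S)\ge\varphi d|S|$ for all $S\subseteq Y$ with $|S|\le Md$. Then*
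$$c(H)\le|Y|/10+C_1|Z|.$$

*Proof.* Let $n=|Y|$ and $C_1=2C_0+1$. By Theorem 1.4 we may assume that $|Z|<n$. Taking $S=Y$ shows that $n>Md$. Choose $1/M\ll1/g\ll1$ with $g\in\mathbb N$, and put
$$k=\lceil\log^2d\rceil,\qquad\lambda=\frac1{8(k+1)},\qquad x=d^{1/(100g)},\qquad q=\frac{x^{10}}d.$$
The notation $O(\cdot)$ hides absolute constants, and $\tilde O(\cdot)$ hides a fixed power of $\log d$. We write $\deg$ for the degree in $H[Y]$.

**Step 1: Random walks spread out.** Let $p_k(v,w)$ be the $k$-step transition probability of the simple random walk on $H[Y]$. We show that
$$\sum_wp_k(v,w)^2\le\frac{32}{Md}\qquad\text{for all }v\in Y.\tag{4.1}$$
This is a standard local Cheeger argument, in the spirit of [13].

Use the inner product $\langle f,f'\rangle=\sum_u\deg(u)f(u)f'(u)$. Let $W$ be the walk operator, let $W'=(I+W)/2$, and let $\mathcal E(f)=\sum_{uw\in E(H[Y])}(f(u)-f(w))^2$. Then $\|W'f\|^2\le\|f\|^2-\mathcal E(f)/2$. If $f\ge0$ is supported on at most $Md$ vertices, then summing over level sets and applying Cauchy–Schwarz gives $\mathcal E(f)\ge\varphi^2\|f\|^2/2$.

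Put $\tau=4/(Md^2)$, and let $f\ge0$ satisfy $\langle f,1\rangle=1$. Then $(f-\tau)^+$ is supported on at most $Md$ vertices and has squared norm at least $\|f\|^2-2\tau$. Hence $\|W'f\|^2\le(1-\varphi^2/8)\|f\|^2$ whenever $\|f\|^2\ge4\tau$. For $f_0=\mathbf 1_v/\deg(v)$ we obtain $\|W'^kf_0\|^2\le4\tau$.

Finally, expand $\langle f_0,W'^{2k}f_0\rangle$ binomially. All terms are non-negative, the even powers of $W$ carry half the weight, and $\|W^jf_0\|$ is non-increasing in $j$. Thus $\|W^kf_0\|^2\le8\tau$, which gives (4.1).

**Step 2: Setting aside a sparse graph $\Gamma$.** Assign each vertex of $Y$ independently and uniformly to one of $8(k+1)$ *layers*. A layer is specified by a *zone* in $\{1,2,3,4\}$, a colour (red or blue), and a height in $\{0,\dots,k\}$. Form $\Gamma_0$ by keeping each edge of $H[Y]$ independently with probability $q$.

Fix a zone and a colour, with layers $U_0,\dots,U_k$. A *route* is a path $u_0\dots u_k$ in $\Gamma_0$ with $u_j\in U_j$ for all $j$. Its *weight* is $\prod_{j<k}(q\lambda\deg(u_j))^{-1}$. For $v\in U_0$, let $\mu_v(w)$ be the total weight of the routes from $v$ to $w$.

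*Claim 1. Given that $v\in U_0$, with probability at least $1-x^{-9}$ we have*
$$\sum_w\mu_v(w)^2\le\frac{81}{\lambda Md}.\tag{4.2}$$

*Proof of Claim 1.* Let $p(w)\le p_k(v,w)\le4/d$ be the probability that the $k$-step walk from $v$ is a path ending at $w$. Put $\nu(w)=\mathbf 1[w\in U_k]\,p(w)/\lambda$. This is the expectation of $\mu_v(w)$ given the layer of $w$. By (4.1) and Chernoff's inequality, $\sum_w\nu(w)^2\le64/(\lambda Md)$ with probability $1-e^{-\Omega(\lambda d/M)}$.

The conditional variance of $\mu_v(w)$ comes from pairs of paths which share an internal vertex. Both can be routes only if their common vertices occur at equal heights. Let $J\subseteq\{1,\dots,k\}$ be the set of heights at which they agree, so that $k\in J$ and $|J|\ge2$. Let $e$ be the number of common edges, which is determined by $J$.

Two independent walks agree at all heights in $J$ with probability at most $(4/d)^{|J|}$. Hence these pairs contribute to $\mathbb E\sum_w(\mu_v(w)-\nu(w))^2$ at most
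$$(4/d)^{|J|}\lambda^{-|J|}q^{-e}=\alpha^{|J|}q^{|J|-e},\qquad\text{where }\alpha=\frac4{\lambda x^{10}}.$$
We have $e<|J|$ unless $J=\{1,\dots,k\}$. So the expectation is at most $2k\alpha^2q+\alpha^k=\tilde O(x^{-10}/d)$. Markov's inequality and the triangle inequality give the claim. ∎

Call $u\in Y$ *irregular* if its number of $\Gamma_0$-neighbours in some layer is not $(1\pm k^{-2})q\lambda\deg(u)$. This has probability at most $e^{-x^9}$. Call a vertex *bad* if it is within distance $2k$ in $H[Y]$ of an irregular vertex, or if it has height $0$ and violates (4.2). The expected number of $j$-cycles in $\Gamma_0$ is at most $nx^{10j}/d$. So we can fix an outcome in which

- at most $x^{-8}n$ vertices are bad;
- every layer has at most $2\lambda n$ vertices;
- at most $n$ edges of $\Gamma_0$ meet an irregular vertex or lie on a cycle of length at most $g$.

Delete the latter edges from $\Gamma_0$ to obtain $\Gamma$, and declare them *spent*. Then $\Gamma$ has girth greater than $g$, and $\Delta(\Gamma)\le2x^{10}$.

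Now consider only routes which start at a vertex that is not bad. The routes from one such vertex have total weight at least $(1-k^{-2})^k\ge0.9$. Also,
$$\text{the routes through a given vertex weigh at most }10,\text{ and those through a given edge at most }x^{-9}.\tag{4.3}$$
Indeed, reversing an initial segment of a route changes its weight by a factor of at most $4$. So the initial segments ending at a given vertex weigh at most $5$ in total. The final segments starting there weigh at most $2$, and a single edge contributes a factor of at most $\alpha$.

**Step 3: Tying paths together.**

*Claim 2. Suppose that at most $x^4n/2$ edges are spent. Consider at most $400d$ families of non-trivial paths in $H\setminus\Gamma$, all edge-disjoint, with the following properties.*

*(a) The paths of each family are vertex-disjoint, have their ends in $Y$, and all avoid one common zone.*

*(b) There are $p\le x^3n$ paths in total, and each vertex is an end of at most $x^4$ of them.*

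*(c) Each vertex has at most $s$ neighbours in $\Gamma$ among the ends of any one family.*

*Then, by spending $\tilde O(p)$ further edges of $\Gamma$, we can form $O(n/M)$ edge-disjoint cycles. They consist of whole paths and newly spent edges, and they contain all but $O(n/M)+\tilde O(sp/x^{10})$ of the paths.*

*Proof of Claim 2.* We treat the families in turn. For a family $\mathcal F$ we work in the zone which it avoids. Let $X$ be the set of vertices of that zone used so far for $\mathcal F$. A route is *available* if it avoids $X$ and all spent edges.

A vertex of height $0$ is *healthy* if it is not bad and its available routes weigh at least $1/2$ in total. By (4.2) and Cauchy–Schwarz, these routes then reach at least $\lambda Md/324$ vertices of height $k$. So in each colour, at most $h=650n/(Md)$ healthy vertices can have pairwise disjoint reach. An end of a path is *healthy* if, in each colour, it has an unspent edge of $\Gamma$ to a healthy vertex.

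We maintain a set of vertex-disjoint *objects*. Each is either a path of $\mathcal F$, or a cycle in which paths of $\mathcal F$ alternate with *links* through the zone. A path is *usable* if both its ends are healthy. A cycle is *usable* if both ends of one of its links are healthy. Deleting that link then gives a path with healthy ends.

Suppose that at least $2h$ objects are usable. In each colour, choose a maximal set of healthy vertices with pairwise disjoint reach. Every healthy vertex of that colour is within distance $2k$ of this set, along available routes. Breadth-first search therefore gives at most $h$ disjoint trees of depth at most $2k$ in that colour, which contain all its healthy vertices and avoid $X$ and the spent edges.

View each usable object as a path. Attach one of its ends to a red tree and the other to a blue tree. This defines a bipartite multigraph on the trees with at least as many edges as vertices. It contains a cycle, which involves at least two objects. Join these objects inside the trees into a single cycle, using links with at most $4k+2$ edges. Spend these edges, and add the internal vertices of the links to $X$.

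An operation on $j\ge2$ objects creates $j$ links and lowers the number of objects by $j-1$. So at most $2|\mathcal F|$ links are ever created, and $|X|=\tilde O(|\mathcal F|)$. When fewer than $2h$ objects are usable, we output the usable cycles. The number of paths of $\mathcal F$ which they miss is at most $2h$ plus the number of unhealthy ends.

It remains to count unhealthy ends. At most $x^4n$ edges are ever spent. Let $B$ consist of the bad vertices and of those vertices of height $0$ which eventually lose weight at least $1/5$ to spent edges. By (4.3), $|B|=O(x^{-5}n)$. Every other unhealthy vertex of height $0$ loses weight at least $1/5$ to $X$, so there are at most $50|X|$ of these.

An end which is not bad has at least $\lambda x^{10}/5$ edges of $\Gamma_0$ to each layer. So an unhealthy end is of one of two kinds.

- It is bad, or it has at least $\lambda x^{10}/10$ edges which are spent or lead to $B$. Over the whole process there are $\tilde O(x^{-5}n)$ such vertices. By (b), they are ends of $\tilde O(n/x)$ paths.
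- It has at least $\lambda x^{10}/10$ edges of $\Gamma$ to the other unhealthy vertices. By (c), $\mathcal F$ has $\tilde O(s|\mathcal F|/x^{10})$ such ends.

Summing over the families proves the claim. ∎

We apply Claim 2 at most $100g$ times, so its assumption on spent edges always holds.

**Step 4: Covering most edges outside $\Gamma$.** Start with $L=H\setminus\Gamma$ and $Z^*=Z$. We perform one round for each $y=x^{100g},x^{100g-1},\dots,x^3$, and at the start of this round we have $e(L)\le yn$.

Each round begins as follows. Add to $Z^*$ all vertices of degree at least $xy$ in $L$, of which there are at most $2n/x$. Then remove from $L$, and set aside, all edges inside $Z^*$.

Suppose that $y\ge x^4$, and put $\ell=y/x^2\ge x^2$. Split $L$ into four graphs, the $i$th of which avoids zone $i$, and apply Lemma 4.2 to each. Cut each edge of the resulting forests independently with probability $1/\ell$. Keep the subpaths which lie between two cut edges. If such a subpath ends in $Z^*$, shorten it by one edge at that end. Drop the paths which are trivial or have more than $k\ell$ edges. Each forest now gives a family satisfying (a), with ends outside $Z^*$.

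A vertex is an end in a given family only if one of at most four specified edges is cut. Hence a vertex is an end of at most $4x^3$ paths in expectation. It also has at most $16x^8$ neighbours in $\Gamma$ among the ends of a given family in expectation. By Chernoff's inequality, the bound $x^4$ in (b), or (c) with $s=100x^8$, fails at a given vertex with probability $e^{-\Omega(x^4)}$. Drop all paths involved in a failure.

The expected number of edges of $L$ outside the kept paths is $O(x^2n+\ell n\log d)$. The second term accounts for the first and last subpaths of the original paths. Fix an outcome with at most three times the expected number of such edges and of cut edges. Then $p=O(x^2n)$, and Claim 2 covers all but $\tilde O(n)$ of the paths. So the number of uncovered edges of $L$ is now
$$O(x^2n)+\tilde O(\ell n)\le yn/x,$$
as required for the next round.

In the last round, where $y=x^3$, pair the edges of $L$ at each vertex of $Z^*$ into cherries, leaving at most one edge per vertex. Regard the edges of $L$ which avoid $Z^*$ as paths too. These paths satisfy (b), and each avoids some zone.

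Say that two paths *conflict* if they intersect or have ends within distance two in $\Gamma$. Each path conflicts with at most $d/2+O(x^{24})<d$ others. So the paths form at most $4d$ families satisfying (a), and (c) with $s=2$. Claim 2 covers all but $O(n/M)$ of them.

**Step 5: Covering the remaining edges.** So far we have used $O(gn/M)$ cycles, and $|Z^*|\le|Z|+200gn/x$. By Theorem 1.4, the edges set aside inside $Z^*$ decompose into at most $C_0|Z^*|$ cycles and edges. Remove these cycles.

The uncovered graph is Eulerian. Apart from the single edges just obtained, it has at most $|Z^*|+O(n/M)$ edges outside $\Gamma$. Repeatedly remove a cycle through an edge outside $\Gamma$. What remains is an Eulerian subgraph of $\Gamma$, to which Lemma 4.3 applies. Altogether,
$$c(H)\le O(gn/M)+O(n/\sqrt g)+(C_0+1)|Z^*|\le n/10+C_1|Z|.\qquad∎$$

## 5. Proof of the main theorem

We now prove Theorem 1.6. Take $\eta_0$, $M$ and $C_1$ from Lemmas 4.1 and 4.4, and fix constants
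$$1/d_0\ll\varepsilon\ll\varphi_1\ll\dots\ll\varphi_{m+1}\ll1/m\ll\zeta\ll\gamma\ll\eta\ll\eta_0,\,1/M,\,1/C_1,$$
where $m$ and $1/\varepsilon$ are integers. Write $d=\Delta(G)$ and $t=\Delta(G)-\delta(G)$.

If $d<d_0$ or $t>\gamma d$, then the theorem follows from Theorem 1.4 for large $C$, since $\kappa\le d$. Otherwise, if $n<(1+3\eta)d$, then $c(G)=d/2$ by Lemma 4.1. So we assume that
$$d\ge d_0,\qquad t\le\gamma d,\qquad n\ge(1+3\eta)d.$$

### 5.1. Partitioning the vertices

A *core* is a non-empty set $Q$ such that $|Q|\le(1+2\eta)d$, $\delta(G[Q])\ge0.9d$, and every vertex outside $Q$ has fewer than $0.9d$ neighbours in $Q$. Its *weight* is
$$\omega(Q)=\min\{\partial Q/(\varepsilon d),\,d\}.$$

**Lemma 5.1.** *For some $i\le m$, with $\beta=\varphi_i^{1/5}$ and $p=\varphi_{i+1}/3$, there are a partition of $V(G)$ into sets called pieces and two further sets $Y,Z$, and a family $\mathcal Q$ of $r$ disjoint cores, with the following properties. Here $N$ is the set of vertices outside these cores and $\Omega=\sum_{Q\in\mathcal Q}\omega(Q)$.*

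*(P1) Each piece $P$ has at most $Md$ vertices, and each of them has at most $\beta^2d/M$ neighbours outside $P$. Every partition of $P$ into two sets of size at least $d/4$ has at least $pd^2$ edges between its parts.*

*(P2) Each $Q\in\mathcal Q$ contains a piece $P$ such that $Q\setminus P\subseteq Z$ and $|Q\setminus P|\le\beta d$. Moreover, $\partial Q\le\beta^2d^2$. All other pieces, which we call large, have more than $(1+\eta)d$ vertices.*

*(P3) $\delta(G[Y])\ge d/3$, and $e(S,Y\setminus S)\ge pd|S|/(2M)$ for all $S\subseteq Y$ with $|S|\le Md$.*

*(P4) $|Z|+\sum_P(1+2\partial P/d)\le r+\zeta(|N|+\Omega)$, where the sum is over all pieces.*

*Proof.* Call a core *light* if $\partial Q\le\varepsilon d^2$. Start $\mathcal Q$ with a maximal family of disjoint light cores. Let $b$ be the sum of their values $\partial Q$, and let $W$ be the set of vertices outside them.

Call $S\subseteq W$ an *$i$-set* if $d/4\le|S|\le Md$ and $\partial S\le\varphi_id^2$. Let $a_i$ be the maximum number of disjoint $i$-sets. Since $a_1\le\dots\le a_{m+1}\le4|W|/d$, some $i\le m$ satisfies $a_{i+1}-a_i\le4|W|/(md)$.

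Fix a family $\mathcal S$ of $a_i$ disjoint $i$-sets. Let $\mathcal S_1$ consist of those members which can be split into two sets of size at least $d/4$ with at most $\varphi_{i+1}d^2/2$ edges between them. Let $\mathcal S_2$ be a maximal family of disjoint $(i+1)$-sets which avoid $\bigcup\mathcal S$. Then $|\mathcal S_1|+|\mathcal S_2|\le a_{i+1}-a_i$. Put the vertices of the members of $\mathcal S_1\cup\mathcal S_2$ into $Z$.

From each member of $\mathcal S\setminus\mathcal S_1$ and each chosen light core, move to $Z$ the vertices with at least $\sqrt{\varphi_i}\,d$ neighbours outside that set. Each set loses at most $\sqrt{\varphi_i}\,d$ vertices. The resulting sets are the pieces, and they satisfy (P1).

Start with $Y=W\setminus\bigcup(\mathcal S\cup\mathcal S_2)$, so that
$$\partial Y\le4\varphi_id|W|+4\varphi_{i+1}d|W|/m+b.$$
Put $\varphi=\varphi_{i+1}/(4M)$. As $Y$ contains no $(i+1)$-set, every $S\subseteq Y$ with $|S|\le Md$ satisfies $\partial S\ge4\varphi d|S|$. As long as possible, move from $Y$ to $Z$ either such a set with $e(S,Y\setminus S)<\varphi d|S|$, or a vertex with fewer than $d/3$ neighbours in $Y$. Each move lowers $\partial Y$ by at least $2\varphi d$ per vertex moved. At the end (P3) holds, and
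$$|Z|\le O\Big(\frac Mm+\frac{M\varphi_i}{\varphi_{i+1}}+\sqrt{\varphi_i}\Big)|W|+O\Big(\frac{Mb}{\sqrt{\varphi_i}\,d}\Big).\tag{5.1}$$

Now consider each piece $P\subseteq W$ with $|P|\le(1+\eta)d$. Repeatedly add to it a vertex with at least $0.9d$ neighbours in the current set. Each addition lowers the boundary by at least $0.8d$, so we obtain a core after at most $2\beta^2d$ additions. Add this core to $\mathcal Q$.

Every vertex of a piece, of a core or of $Y$ has more than $0.1d$ neighbours in that set. So the added vertices come from $Z$, and all the cores are disjoint. This gives (P2).

By maximality, the new cores are not light, so each has weight $d$. Hence $|W|\le|N|+2\Omega$. Also $b/d\le\varepsilon\Omega$. The pieces inside $W$ contribute $O(\beta^2|W|)$ to the sum in (P4). The piece inside a light core $Q$ contributes $1+O(\partial Q/(\sqrt{\varphi_i}\,d))$. Together with (5.1), this gives (P4). ∎

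From now on, "core" means a member of $\mathcal Q$. Note that $\varepsilon\ll\beta\ll p$, and that $\partial P\le\beta^2d^2$ for every piece $P$.

### 5.2. Saving cycles at the cores

Put $\kappa_0=\lfloor\gamma\kappa\rfloor$.

**Lemma 5.2.** *There are a set $\mathcal C$ of edge-disjoint cycles and integers $0\le s(Q)\le100\gamma d$ such that at least $s(Q)$ of the cycles sweep $Q$, and*
$$\sum_{Q\in\mathcal Q}s(Q)-|\mathcal C|\ge\frac{\gamma\Omega}{400}+\frac{\eta\kappa_0r}{4800}-\frac r\varepsilon-\frac{\eta|N|}{100}.\tag{5.2}$$
*Moreover, after these cycles are removed, the following hold.*

*(i) Each vertex of $N$ has lost at most $\sqrt d$ edges inside $N$.*

*(ii) Each vertex of a core still has at least $0.75d$ neighbours in that core. If it lies in a piece, then it has lost at most $250\gamma d$ of them.*

*Proof.* We call the left side of (5.2) the *gain*.

**Step 1: Turning exits into gain.** Suppose that the cores are coloured red and blue, and that a set $A\subseteq N$ is given. An *exit* is a path with one or two edges from a red core to a blue core or to $A$, whose middle vertex (if any) lies in $N\setminus A$. A *system* is a set of edge-disjoint exits with distinct middle vertices, in which exits from the same red core are vertex-disjoint.

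We group the exits of a system of size $e$ into circuits, which will later become cycles. Consider each blue core in turn.

- While two red cores each have at least four unused exits to it, take two exits from each, with four distinct ends. This circuit visits the blue core twice and will sweep both red cores.
- If one red core still has at least four unused exits to it, pair them up. Each pair will sweep this red core and the blue core.

Now regard the unused exits as edges of a bipartite multigraph on $\mathcal Q\cup A$. All multiplicities are at most three. Keep one edge from each parallel class, and remove cycles until a forest remains. A cycle with $2j\ge4$ exits will sweep its $j$ red cores.

Each circuit has gain at least a quarter of its number of exits. So the system has gain at least
$$\frac e{12}-\frac{r+|A|}4.\tag{5.3}$$
If every red core has at most $u$ exits, then every core is to be swept at most $u/2$ times.

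**Step 2: Exits from connectivity.** Both $Q$ and its complement have more than $\kappa_0$ vertices. By König's theorem, each core $Q$ therefore has a matching of $\kappa_0$ edges leaving it. Take $A=N$ and colour the cores at random. Each matching edge is an exit from its core with probability at least $1/4$. So some system has gain at least
$$g_1=\frac{\kappa_0r}{48}-\frac{r+|N|}4.$$

**Step 3: Exits from the boundary.** Put $\theta=\eta\varepsilon/100$. Colour the cores at random, and put each vertex of $N$ into $A$ with probability $\theta$. Consider an edge $vz$ leaving a core $Q$, where $v\in Q$. Call it *eligible* if $Q$ is red and one of the following holds:

- $z$ lies in a blue core;
- $z\in N\setminus A$, and $z$ has at least $\theta d/50$ neighbours in $A$ or in blue cores.

Since $z$ has at least $0.09d$ neighbours outside $Q$, the edge is eligible with probability at least $1/8$.

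We build $1/\varepsilon$ systems. For each system, select each eligible edge $vz$ leaving $Q$ independently with probability $\gamma\varepsilon\omega(Q)/\partial Q\le\gamma/d$. If $z\in N$, extend the edge to a uniformly random neighbour of $z$ in $A$ or in a blue core. In expectation, each core has at most $\gamma\varepsilon d$ exits per system. Discard an exit in any of the following cases, whose probabilities we bound given that the exit is present.

- In its system, it meets another exit from the same core or shares its middle vertex with another exit. This has probability $O(\gamma+\gamma\varepsilon/\theta)=O(\gamma/\eta)$.
- Its core has more than $100\gamma\varepsilon d$ other exits in its system. This has probability at most $1/100$.
- It shares an edge with an exit of another system, or one of its vertices lies in more than $\sqrt d$ exits altogether. The expected number of exits through any vertex is bounded in terms of $\varepsilon$ and $\theta$. So this has probability at most $1/100$ for large $d$.

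Thus each exit survives with probability at least $1/2$, and the expected total number of surviving exits is at least $\gamma\Omega/16$. By (5.3), for some outcome the systems have total gain at least
$$g_2=\frac{\gamma\Omega}{192}-\frac r{4\varepsilon}-\frac{\eta|N|}{400}.$$

**Step 4: Forming the cycles.** Use the best of three options: the circuits of Step 2, those of Step 3, or none. The gain is at least $\eta g_1/100+g_2/2$, which implies (5.2). In each case $s(Q)\le100\gamma d$, and (i) holds.

Complete the circuits in turn. In a core which is to be swept, join the two distinct ends by an uncovered Hamilton path of the core. At any other visit to a core, join the two ends, if they are distinct, through a common neighbour in the core. Choose this neighbour outside the cycle under construction, and among the vertices used fewer than $\beta d$ times for this purpose. Since $\partial Q\le\beta^2d^2$, the latter condition excludes at most $\beta d$ vertices.

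Inside its core, a vertex loses at most $200\gamma d+2\beta d+2$ edges, plus one for each of its edges leaving the core. So (ii) holds throughout, and all the required paths exist. ∎

Remove the cycles of $\mathcal C$. The uncovered graph is still Eulerian, and we work in it from now on.

### 5.3. Covering the edges outside the pieces

**Guests.** A *guest* of a piece $P$ is a vertex outside $P$ with more than $\beta d$ neighbours in $P$. There are at most $\beta d$ guests of $P$, and they lie in $Y\cup Z$. If $P$ lies in a core $Q$, then all vertices of $Q\setminus P$ are guests of $P$.

Let $G_P$ consist of the edges inside $P$ and the edges from the guests of $P$ to $P$. We omit one edge at a guest where necessary, so that every guest has even degree in $G_P$.

**Ears.** An *ear* of $P$ is a pair of edges leaving $P$ with distinct ends in $P$, whose other ends either coincide or lie in one common piece. We partition most of the edges which leave a piece, and lie in no $G_P$, into ears.

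- Between a piece and a vertex of $Y\cup Z$, pair the edges into cherries.
- Between two pieces, remove pairs of disjoint edges for as long as possible, and assign each pair to either piece. The remaining edges form a star. Pair them into cherries, which are ears of the piece containing the leaves.

At most one edge is *left over* between a piece and any other piece or any vertex of $Y\cup Z$.

A piece has at most $\beta^2d^2$ ears, and each vertex lies in at most $\beta d$ of them. Greedily, we split the ears of each piece into at most $6\beta d$ *bundles*, each consisting of at most $2\beta d$ vertex-disjoint ears.

**Contraction.** Each piece $P$ meets an even number of leftover edges. Partition $P$ into at most $1+2\partial P/d$ *groups*, each meeting an even number, at most $d$, of leftover edges. To do so, first pair up the vertices which meet an odd number, and then fill the groups greedily.

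Let $H$ consist of the leftover edges and the edges inside $Y\cup Z$, with each group contracted to a vertex. Then $H$ is simple and Eulerian, and $\Delta(H)\le d$. By (P3) and Lemma 5.2(i), we can apply Lemma 4.4 with $\varphi=p/(4M)$, counting the groups as part of $Z$. By (P4), $H$ decomposes into at most
$$|Y|/10+C_1\big(r+\zeta(|N|+\Omega)\big)\tag{5.4}$$
cycles.

**Linking.** We turn each cycle of $H$ and each bundle into one cycle of $G$, by adding *links* inside the pieces.

For a cycle of $H$, we link the two ends in each group which it visits, unless they coincide. For a bundle of $P$, we link the two outer ends of each ear, unless they coincide. We then link the ears cyclically inside $P$.

In any one piece, each cycle needs at most $2\beta d$ links, and at most $\beta^2d^2$ links are needed altogether. Choose the links in turn as shortest uncovered paths inside the piece. Their interiors should avoid the cycle under construction, and also all vertices which have already been interior to $\beta d$ such links.

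If $P$ lies in a core $Q$, we make one exception. The last link in $P$ of each bundle of $P$ is a path in $G_P$ through all vertices of $Q$ not yet on the cycle. Thus the cycle of this bundle sweeps $Q$.

To see that the links exist, assume inductively that the ordinary links have length at most $4M$. Then $O(M\beta d)$ vertices of a piece are forbidden at any time, and each vertex of a piece loses at most $20\beta d$ edges to links. So the available graph in the piece has minimum degree at least $0.9d$.

This graph is connected. For a large piece this follows from (P1) and $\beta\ll p$, and for a piece in a core it follows from the minimum degree. Hence its diameter is at most $4M$. For an exceptional link, Lemma 5.2(ii) shows that the available part of $G_P[Q]$ has minimum degree at least $0.7d$. So it has the required Hamilton path.

### 5.4. Decomposing the pieces

All uncovered edges now lie in the graphs $G_P$. Every guest has even uncovered degree in $G_P$, and a vertex of $P$ has no uncovered edges outside $G_P$. So the uncovered part $G'_P$ of $G_P$ is Eulerian.

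Suppose first that $P$ lies in a core $Q$ and has $u$ bundles. Each vertex of $Q$ lies on at least $s(Q)+u$ of our cycles. All other guests have degree less than $0.9d\le d-2s(Q)-2u$ in $G'_P$. Hence $\Delta(G'_P)\le d-2s(Q)-2u$.

The guests are independent in $G'_P$, and $\delta(G'_P[P])\ge(1-300\gamma)d\ge(1-\eta_0)|P|$. By Lemma 4.1, the bundles of $P$ and the graph $G'_P$ together need at most $d/2-s(Q)$ cycles. Counting degrees in $Q$ gives $(d-t)|Q|\le|Q|^2+\partial Q$. Therefore
$$\frac d2\le\frac{|Q|}2+\frac t2+\frac{\partial Q}d\le\frac{|Q|}2+\frac t2+\zeta\omega(Q).\tag{5.5}$$

Suppose next that $P$ is large. Then $G'_P$ has at most $(M+1)d$ vertices and minimum degree at least $\beta d-1$. Consider a partition $A\cup B$ of its vertex set with $|A\cap P|\le|B\cap P|$.

- If $|A\cap P|\ge d/4$, then $e(A,B)\ge pd^2/2$.
- If $\beta d/2\le|A\cap P|<d/4$, then every vertex of $A\cap P$ has at least $d/2$ neighbours in $B$.
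- If $|A\cap P|<\beta d/2$, then every vertex of $A$ has at least $\beta d/3$ neighbours in $B$.

So Theorem 1.3(ii) applies and gives $c(G'_P)\le d/2+\beta d$. Including its bundles, $P$ needs at most $d/2+7\beta d\le(1/2-\eta/3)|P|$ cycles.

The large pieces and $Y$ are disjoint subsets of $N$. Adding up all our cycles, and using (5.4) and (5.5), we obtain
$$c(G)\le\frac n2-\frac{\eta|N|}3+\Big(\frac t2+C_1\Big)r+(C_1+1)\zeta(|N|+\Omega)-\Big(\sum_{Q}s(Q)-|\mathcal C|\Big).$$
Since $\zeta\ll\gamma\ll\eta\ll1/C_1$, inequality (5.2) gives
$$c(G)\le\frac n2+\Big(\frac t2+C_1+\frac1\varepsilon\Big)r-\frac{\eta\kappa_0r}{4800}-\frac{\eta|N|}4.$$
Finally, $\kappa_0\ge\gamma\kappa-1$ and $\kappa\le d$. Every core has between $d/2$ and $2d$ vertices, so $r\le2n/d$ and $r+|N|/d\ge n/(2d)$. It follows that
$$c(G)\le\frac n2+\Big(t+2C_1+\frac2\varepsilon+2-\frac{\eta\gamma\kappa}{9600}\Big)\frac nd.$$
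This proves Theorem 1.6. ∎

## 6. Concluding remarks

### 6.1. The dependence on the connectivity

The term $\kappa n/\Delta$ in Theorem 1.6 has the right order for regular graphs.

**Proposition 6.1.** *For all positive even $d$ and $k$ with $2k\le d$, there are arbitrarily large $k$-connected $d$-regular graphs $G$ with $c(G)\ge n/2-(k+1)n/d$, where $n=|V(G)|$.*

*Proof.* Arrange $r\ge3$ copies of $K_{d+1}$ cyclically, and delete a matching with $k$ edges from each. Using each of the $2k$ affected vertices of a copy once, join consecutive copies by matchings of size $k$. The resulting graph is $d$-regular and $k$-connected.

In any cycle decomposition, at least $d/2$ cycles meet a given copy, and at most $k$ of them leave it. Hence $c(G)\ge r(d/2-k)$, which gives the bound. ∎

### 6.2. Regular graphs of small connectivity

Dropping the connectivity assumption from Theorem 1.5 would have a strong consequence for arbitrary graphs.

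**Proposition 6.2.** *If Hajós' conjecture holds for all regular Eulerian graphs of sufficiently large degree, then every Eulerian graph $F$ on $h$ vertices satisfies $c(F)<h$.*

*Proof.* Let $d>\Delta(F)$ be large and even. For each $v\in V(F)$, take a new copy of $K_{d+1}$, delete a matching with $(d-d_F(v))/2$ edges from it, and join the ends of these edges to $v$. The resulting graph $G$ is $d$-regular and has $h(d+2)$ vertices.

Every cycle of $G$ lies in $F$ or in a single copy together with its vertex $v$. So $c(G)\ge c(F)+hd/2$, and the conjecture for $G$ gives $c(F)\le h-1/2$. ∎

It seems more promising to weaken the assumption on the degrees. We expect that there is a constant $K$ for which Hajós' conjecture can be proved for all $K$-connected Eulerian graphs. Our method does not reach this. The missing case includes vertices which dominate large sparse parts of the graph.
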